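\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Oh}{\mathcal{O}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}{Observation}

\title{Closing the gap for contiguous moldable task scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In Contiguous Moldable Task Scheduling, each job receives an interval of machines, its processing time is an arbitrary function of the length of this interval, and the makespan is to be minimized. No polynomial algorithm has a ratio below $3/2$ unless $\mathrm{P}=\mathrm{NP}$. The best published ratio has been $2$ since the 1990s. Smaller ratios require monotone jobs, special cases such as Strip Packing, or a pseudo-polynomial running time.

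We close this gap with a $(3/2+\eps)$-approximation whose running time is polynomial in the number of jobs and in the logarithm of the number of machines. For Strip Packing, the algorithm can be implemented with $\Oh_\eps(1)\cdot n\log n$ operations. The main tool is a repacking lemma. It overfills all boxes for tall jobs except one, and it recovers the excess width, without any rounding error, from that one box.
\end{abstract}

\section{Introduction}

An instance of Contiguous Moldable Task Scheduling consists of $n$ jobs and $m$ machines arranged on a line. Job $j$ has a nonempty set $M_j\subseteq\{1,\dots,m\}$ of permitted machine numbers and a processing time $p_j(i)\in\mathbb{N}$ for each $i\in M_j$. A schedule gives each job a number $i\in M_j$, an interval of $i$ consecutive machines and a starting time, so that no machine runs two jobs at once. We write $\OPT$ for the smallest makespan and $p_{\max}$ for the largest processing time.

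The number $m$ is encoded in binary, and we make no monotonicity assumption. We only require that
\[
\psi_j(t):=\min\{i\in M_j \mid p_j(i)\le t\}\qquad(\min\emptyset=\infty)
\]
can be evaluated in polynomial time. This holds if the pairs $(i,p_j(i))$ are listed in the input. It also holds if $p_j$ is non-increasing on $\{1,\dots,m\}$ and given by an oracle.

Jansen and Rau~\cite{JR19} showed that the ratio $5/4+\eps$ can be reached when the running time may be polynomial in $m$, which matches a lower bound from~\cite{HJRS}. In polynomial time the lower bound is $3/2$. Indeed, unit-time jobs that need $a_1,\dots,a_n$ of $m=\frac12\sum_j a_j$ machines have makespan $2$ exactly if the numbers form a yes-instance of Partition. The best published upper bound is $2$~\cite{TWY,LT,Stein}; see also the recent overview in~\cite{EJO}. We prove that the lower bound is the right one.

\begin{theorem}\label{thm:main}
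For every $\eps>0$, there is a deterministic $(3/2+\eps)$-approximation for Contiguous Moldable Task Scheduling with running time $n^{\Oh_\eps(1)}\cdot(\log m+\log p_{\max})^{\Oh(1)}$, where an evaluation of $\psi_j$ counts as one step.
\end{theorem}

Geometrically, each job offers a set of rectangular \emph{shapes}, and one shape per job has to be packed into a strip of width $m$. Strip Packing is the case of one shape per job, and Strip Packing with rotations by 90 degrees needs at most two. Theorem~\ref{thm:main} covers both. With one shape per job, almost all guessing can be removed from the algorithm.

\begin{theorem}\label{thm:strip}
For every $\eps>0$, there is a $(3/2+\eps)$-approximation for Strip Packing that uses $\Oh_\eps(1)\cdot n\log n$ arithmetic operations.
\end{theorem}

\subsection*{Related Work}

\paragraph{Strip Packing.}
The study of this problem goes back to Baker, Coffman and Rivest~\cite{BCR}. Schiermeyer~\cite{Sch} and Steinberg~\cite{Stein} obtained the absolute ratio $2$. The best published ratio is $5/3+\eps$, due to Harren, Jansen, Pr\"adel and van Stee~\cite{HJPS}. The ratio $3/2+\eps$ is known for two related problems: packings that must be separable by guillotine cuts~\cite{KLMSW}, and Demand Strip Packing, where items may be sliced vertically~\cite{EHRW}.

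We use two standard properties of the Next Fit Decreasing Height algorithm (NFDH).

\begin{lemma}[see \cite{CGJT}]\label{lem:nfdh}
\begin{enumerate}
\item[(a)] NFDH packs items of total area $A$ and maximum height $h_{\max}$ into a strip of width $1$ and height $2A+h_{\max}$.
\item[(b)] Given a box of size $w\times h$ with $w,h\le1$ and items whose sides are at most $\eta$, NFDH packs either all items or items of total area at least $wh-2\eta$.
\end{enumerate}
\end{lemma}

For (b) we may assume $w,h\ge\eta$. If an item remains, each shelf is filled to a width of at least $w-\eta$ with items at least as high as the next shelf. Counting the first shelf that does not fit, the packed area is at least $(w-\eta)(h-\eta)$.

\paragraph{Moldable Task Scheduling.}
The ratio $2$ follows by combining the allotment procedures of Turek, Wolf and Yu~\cite{TWY} or Ludwig and Tiwari~\cite{LT} with Steinberg's algorithm. With a running time polynomial in $m$, Jansen and Th\"ole~\cite{JT} obtained $3/2+\eps$, which was improved to $5/4+\eps$ in~\cite{JR19}. Without the contiguity requirement, Jansen~\cite{J12} gave a polynomial $(3/2+\eps)$-approximation. Monotone jobs are easier, because for them the case $m\ge 8n/\eps$ has a fully polynomial approximation scheme~\cite{JL}. Edler, Jansen and Ohnesorge~\cite{EJO} recently gave a fast algorithm with ratio about $1.4353+\eps$ for monotone jobs.

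\subsection*{Methodology and Organization of this Paper}

Scale the width of the strip and the optimal height to $1$, and call an item \emph{tall} if its height exceeds $1/2$. Known techniques divide a packing into a constant number of boxes, and a linear program assigns all but a constant number of jobs to them. The difficulty lies in the remaining tall items. They are very narrow, but they cannot go on top of the packing, and fitting them into their boxes is as hard as Partition.

We avoid this problem by \emph{overfilling}. One box for tall items, the \emph{donor}, hands some of its items to each of the others, so that none of them has unused width. These boxes become slightly wider, and the donor becomes narrower by exactly the same total amount.

Suppose the donor has height $h$. Moving the items above and below it out of the way costs height $1-h$. Making the other boxes high enough for its items costs $h-1/2$. The sum is $1/2$, whatever $h$ is. The only exact information this argument needs about the unplaced tall items is their total width. A linear program preserves that quantity even when it also chooses the shapes.

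Section~\ref{sec:simple} presents overfilling for the case that only tall items remain. Section~\ref{sec:general} adds the remaining short items. Either they fit into the gaps created by overfilling, or one of their boxes allows a different repair. Section~\ref{sec:structure} constructs the boxes, and Section~\ref{sec:algorithms} contains the algorithms.

Several ingredients come from earlier work. Lifting the upper part of a packing appears in~\cite{JT,JR19}, and opening a slot for leftover items appears in~\cite{HJPS,EHRW}. The partition into boxes is a variant of those in~\cite{NW,JR19}. We also use linear grouping~\cite{KR}, the sparsity of basic solutions of assignment programs~\cite{LST}, and dual approximation~\cite{HS}. The new parts are Lemmas~\ref{lem:overfill} and~\ref{lem:repack} and the way the linear program is made to satisfy their assumptions.

\section{The Simplified Case}\label{sec:simple}

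We write $w(\cdot)$ and $h(\cdot)$ for the width and height of an item or a box, and $w(Z)$ for the total width of a set $Z$ of items. In a \emph{row box}, the items stand side by side on the bottom, starting at the left and without gaps. A row box is \emph{tall} if its height exceeds $1/2$, and \emph{short} otherwise.

Fix an integer $k\ge2$, let $\mu:=1/(100k)$, and let $S>0$. We consider a partial packing with the following properties.
\begin{enumerate}
\item[(P1)] The unit square is partitioned into at most $k$ boxes, some of which are row boxes. Every placed item lies inside one box.
\item[(P2)] There is a set $F$ of unplaced items of height at most $1$. For every tall row box $B$ there is a number $f_B\ge0$, not larger than the unused width of $B$, such that
\[
w(F)\le\sum_B f_B\le S.
\]
\item[(P3)] One tall row box $J$, the \emph{donor}, contains pairwise disjoint sets of items $Z_0,Z_1,\dots,Z_k$ with
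\[
w(Z_1)=S,\qquad w(Z_i)\ge S\quad(2\le i\le k),\qquad w(Z_0)\ge k^2S.
\]
Their union $Z$ satisfies $w(Z)\le\mu$. In particular, $S\le\mu$.
\end{enumerate}
Let $[b,1-a]$ be the vertical range of $J$. We set
\begin{equation}\label{eq:par}
h:=1-a-b,\qquad \sigma:=h-\tfrac12,\qquad \beta:=\max\{a,b,\sigma\}.
\end{equation}
Then $\sigma>0$ and $a+b+\sigma=1/2$.

\begin{lemma}[Overfilling]\label{lem:overfill}
If (P1)--(P3) hold, the placed items and the items of $F$ can be packed into $[0,1]\times[0,3/2]$. Moreover, the following pairwise non-overlapping rectangles remain empty:
\begin{enumerate}
\item[(i)] one rectangle of width $k^2S$ and height $1/2$;
\item[(ii)] at most $k+1$ rectangles of height $\beta$ and total width at least $1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Remove $Z$ from $J$ and push the other items of $J$ to the left. Split off the rightmost part of $J$ of width $w(Z)+f_J\le2\mu$ as a new box $J'$, which is empty. What remains of $J$, if anything, is treated as an ordinary box.

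Let $\mathcal{T}$ be the set of tall row boxes other than $J$. Give each $B\in\mathcal{T}$ its own set $Z_B$ among $Z_1,\dots,Z_k$, and define
\[
\Delta_B:=w(Z_B)-f_B,\qquad \Delta:=\sum_{B\in\mathcal{T}}\Delta_B .
\]
Since $f_B\le S\le w(Z_B)$, we have $\Delta_B\ge0$. Since $Z_0$ is not used, $\Delta<w(Z)\le\mu$.

\medskip\noindent\emph{Step 1: Lifting.}
Call a box \emph{lower} if its top is at most $b$, \emph{upper} if its bottom is at least $1-a$, and \emph{middle} otherwise. We lift every box, together with its items, by
\[
\begin{cases}
0 & \text{if it is a lower box,}\\
b & \text{if it is a middle box with bottom below } 1/2,\\
b+\sigma & \text{if it is a middle box with bottom at least } 1/2,\\
b+\sigma+a=1/2 & \text{if it is an upper box.}
\end{cases}
\]
On every vertical line these amounts are non-decreasing from bottom to top, so no overlap arises. Afterward, the lower, middle and upper boxes lie in three separate layers with vertical ranges
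\[
[0,b],\qquad [b,3/2-a],\qquad [3/2-a,3/2].
\]
The middle layer has height $h+1/2>1$.

\medskip\noindent\emph{Step 2: Extending the tall boxes.}
Before the lifting, each $B\in\mathcal{T}$ was crossed by the line at height $1/2$, and $b<1/2<1-a$. Hence $B$ is a middle box and was lifted by $b$. Every box above it was lifted by at least $b+\sigma$. We can therefore extend $B$ upward by $\sigma$ within the middle layer. Its height then exceeds $1/2+\sigma=h$, so it is high enough for every item of $Z$.

Every box below $J'$ is a lower box, and every box above $J'$ is an upper box. We can therefore extend $J'$ to the full height of the middle layer.

\medskip\noindent\emph{Step 3: Exchanging width.}
The horizontal ranges of $J'$ and of the boxes in $\mathcal{T}$ have disjoint interiors, since one horizontal line crossed all these boxes. Let $\varphi$ be the increasing piecewise linear function with $\varphi(0)=0$ that lengthens the range of each $B\in\mathcal{T}$ by $\Delta_B$, shortens the range of $J'$ by $\Delta$, is linear on each of these ranges, and has slope $1$ elsewhere. Then $\varphi(1)=1$ and $|\varphi(x)-x|\le\mu$ for all $x$.

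Apply $\varphi$ to the horizontal coordinates of all boxes in the middle layer. They remain non-overlapping. Only $J'$ becomes narrower, because no other box of this layer overlaps its horizontal range. We translate the items of each box together with its left side.

Each $B\in\mathcal{T}$ now has unused width at least $f_B+\Delta_B=w(Z_B)$, and we place $Z_B$ at its right end. Let $Z':=Z\setminus\bigcup_{B\in\mathcal{T}}Z_B$. The new width of $J'$ is
\[
w(Z)+f_J-\Delta=w(Z')+f_J+\sum_{B\in\mathcal{T}}f_B\ \ge\ w(Z')+w(F).
\]
Hence $Z'$ and $F$ fit side by side on the bottom of $J'$, and all items are placed. We keep the items of $Z_0\subseteq Z'$ consecutive. They have height at most $h$, so rectangle (i) fits above them.

\medskip\noindent\emph{Step 4: Finding the other empty rectangles.}
Consider the boxes as they were just before Step~1. Their vertical sides divide $[0,1]$ into at most $k+1$ intervals. Remove a piece of length $2\mu$ from both ends of each interval $I$, and call the rest, which may be empty, the \emph{core} of $I$. The cores have total length at least $1-4\mu(k+1)\ge1/2$.

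No side of a box has moved horizontally by more than $\mu$. So a box can reach the core of $I$ only if its original horizontal range contained $I$. In particular, $J'$ reaches no core, as its original width was at most $2\mu$. The items of $Z_B$ reach no core either, since they lie within distance $2\mu$ of the original right side of $B$. Thus the extensions from Step~2 are unused above every core.

The boxes whose range contained $I$ formed a column from height $0$ to height $1$. List their lifts from bottom to top, and add $0$ in front and $1/2$ at the end. This is a non-decreasing sequence with values in $\{0,b,b+\sigma,b+\sigma+a\}$. Two consecutive entries must differ by at least $\beta$, which gives an empty rectangle of height $\beta$ spanning the core of $I$. These are the rectangles (ii).
\end{proof}

\section{Repacking in the General Case}\label{sec:general}

We now allow unplaced items that belong to short row boxes. Their height can be as large as $1/2$, and Lemma~\ref{lem:overfill} leaves no room on top of the packing. Call a short row box \emph{critical} if its height exceeds $\beta$. We add two properties.
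\begin{enumerate}
\item[(P4)] All items in short row boxes have width at most $\mu$. There is a further set $L$ of at most $k$ unplaced items of width at most $\mu$. Each of them has a \emph{home}, which is a short row box at least as high as the item.
\item[(P5)] Some critical box has width at least $S$, or every item of $L$ with a critical home has width at most $kS$.
\end{enumerate}

\begin{observation}\label{obs:fit}
Items of height at most $t$, width at most $\mu$ and total width at most $1/4$ fit into any collection of at most $k+1$ empty rectangles of height $t$ and total width at least $1/2$.
\end{observation}

To see this, fill the rectangles one after the other. This wastes a total width of at most $(k+1)\mu<1/4$.

\begin{lemma}[Repacking]\label{lem:repack}
If (P1)--(P5) hold, the placed items and the items of $F\cup L$ can be packed into $[0,1]\times[0,3/2]$.
\end{lemma}

\begin{proof}
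We distinguish the two alternatives of (P5).

\medskip\noindent\emph{Case 1: Some critical box $G$ has width at least $S$.}
As $h(G)>\max\{a,b\}$, the vertical range of $G$ lies neither in $[0,b]$ nor in $[1-a,1]$. So some height $y$ is interior to the vertical ranges of both $G$ and $J$.

Lift every box whose bottom is at least $y$ by $1/2$. Each box with bottom below $y$ and top at least $y$ now has an empty rectangle of its own width and height $1/2$ directly above it. These are at most $k$ rectangles of total width $1$, and two of them lie on $G$ and $J$.

Reorder $J$ so that $Z_1$ is leftmost, and remove $Z_1$. This opens a slot of width $S$ and height $h+1/2>1$, into which we place $F$.

Next, remove from $G$ all items that overlap its leftmost part of width $S$. Their total width is at most $S+\mu\le2\mu$. This opens a slot of width $S$ and height
\[
h(G)+\tfrac12>\sigma+\tfrac12=h,
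\]
into which we place $Z_1$.

At most $k$ empty rectangles of height $1/2$ remain, and their total width is $1-2S\ge1/2$. The items of $L$ and those removed from $G$ have height at most $1/2$ and total width at most $(k+2)\mu\le1/4$. They fit by Observation~\ref{obs:fit}.

\medskip\noindent\emph{Case 2: Every item of $L$ with a critical home has width at most $kS$.}
Apply Lemma~\ref{lem:overfill}. The items of $L$ with a critical home have total width at most $k^2S$ and height at most $1/2$, so they fit into rectangle (i). The other items of $L$ have height at most $\beta$. By Observation~\ref{obs:fit}, they fit into the rectangles (ii).
\end{proof}

Both proofs are constructive and take linear time for fixed $k$.

\section{Structure Result}\label{sec:structure}

In this section the shapes are fixed. Let $1/\eps\ge10$ be an even integer. For $\delta\le\eps$ with $1/\delta\in\mathbb{N}$, define
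\[
\gamma:=\eps\delta,\qquad C:=2^{1/\delta^3},\qquad k_{\max}:=C\cdot3^{100C/\delta},\qquad \eta=\eta(\delta):=\gamma/k_{\max}.
\]
Let $\delta_0:=\eps$ and $\delta_{i+1}:=\eta(\delta_i)$. Given $\delta$, we call an item of width $w$ and height $h$
\begin{itemize}
\item \emph{high} if $h>\delta$, and in particular \emph{tall} if $h>1/2$;
\item \emph{horizontal} if $h\le\eta$ and $w>\delta$;
\item \emph{small} if $h\le\eta$ and $w\le\eta$;
\item \emph{medium} otherwise.
\end{itemize}
A medium item has height at most $\delta$ and a side with length in $(\eta,\delta]$. The \emph{rounded height} of a high item is its height rounded up to a multiple of $\gamma$. Since $1/2$ is a multiple of $\gamma$, the rounded height exceeds $1/2$ exactly for tall items.

Stack the horizontal items in order of non-increasing width, and cut the stack at the multiples of $\eps$ into \emph{groups} $1,\dots,q$. An item may be shared by two groups. Let $u_i$ be the smallest width in group $i$.

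Finally, given an integer $R\ge0$, let $k:=C(R+1)$ and $\mu:=1/(100k)$. We \emph{mark} the $R$ widest high items and, among the other tall items, the $200k^5+k$ widest. Ties are broken by index, and if there are too few items, we mark all of them.

\begin{lemma}[Structure Lemma]\label{lem:structure}
Suppose the items can be packed into a rectangle of width $1$ and height $1/(1+2\eps)$. Then there are $\delta\in\{\delta_0,\dots,\delta_{2/\eps-1}\}$, a number $R$ with $k\le k_{\max}$, and a partition of the unit square into at most $k-2$ boxes whose vertical coordinates are multiples of $\eta$. Each box is a \emph{single box}, a \emph{row box}, a \emph{stack box} or a \emph{free box}, and the following holds.
\begin{enumerate}
\item[(a)] The medium items have total area at most $\eps$. Every unmarked high item has width at most $\mu$.
\item[(b)] Each single box holds one marked item. The other marked items are tall and lie uncut in tall row boxes.
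\item[(c)] After being cut by vertical lines, the unmarked high items fit into the remaining width of the row boxes. Each piece lies in a box whose height is the rounded height of its item.
\item[(d)] Each stack box has one of the widths $u_i$. After being cut by horizontal lines, the horizontal items can be stacked in these boxes, except for pieces of total height at most $2\eps$.
\item[(e)] The total area of the free boxes is at least that of the small items.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: Choosing the parameters.}
Each item is medium for at most two of the $2/\eps$ candidates for $\delta$, and the total area is at most $1$. So for some candidate the medium items have area at most $\eps$. We fix this $\delta$.

Let $w_1\ge w_2\ge\dots$ be the widths of the high items, followed by zeros. Their sum is at most $1/\delta$. If $w_r>1/(100Cr)$ held for all $r\le3^{100C/\delta}$, the sum would exceed $\ln(3^{100C/\delta})/(100C)>1/\delta$. Hence there is an $R$ with $k\le k_{\max}$ and $w_{R+1}\le\mu$. This proves (a).

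\medskip\noindent\emph{Step 2: Aligning the high items.}
Stretch the packing vertically by the factor $1+2\eps$. A high item of height $h$ now has a slot of height at least $h+2\gamma$. Inside this slot we enlarge it to its rounded height and place its bottom at a multiple of $\gamma$. We call its vertical range its \emph{window}. All other items keep their size and stay in their slots.

The horizontal lines at the multiples of $\gamma$ divide the square into \emph{grid rows}. A \emph{long gap} is a maximal part of a grid row that has the full height $\gamma$, overlaps no high item, and has width greater than $\delta$. There are at most $1/(\delta\gamma)\le\delta^{-3}$ long gaps, and together they cover all horizontal items.

\medskip\noindent\emph{Step 3: Single boxes and row boxes.}
Each of the $R$ widest high items becomes a single box. Draw vertical lines through the whole square at the sides of these boxes and of the long gaps. Each line cuts at most one tall item. If it cuts a marked tall item, we make that item a single box too and draw lines at its sides. The new lines cut no tall item, because tall items have horizontal ranges with disjoint interiors.

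The lines divide the square into at most $6(R+\delta^{-3})+1$ \emph{zones}. Each single box and each long gap either spans a zone or does not overlap it.

The \emph{pattern} of a vertical line is the set of windows of the high items it crosses, not counting those in single boxes. There are at most $3^{1/\gamma}$ patterns, since each grid row starts a window, continues one, or belongs to none. A pattern contains at most one window longer than $1/2$.

Cut each zone into slabs of constant pattern. Permute the slabs so that equal patterns form one block, and so that blocks with the same window longer than $1/2$ are adjacent. This leaves the single boxes and the long gaps unchanged.

In each zone, every window longer than $1/2$ now defines one tall row box. It contains all pieces of tall items with this window in this zone. A marked tall item outside the single boxes lies in only one zone, so all its pieces are in the same box and can be joined again.

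Every other window of a block defines a short row box. Each maximal vertical interval of a block that is not covered by a window, a single box or a long gap defines a free box. This proves (b) and (c).

\medskip\noindent\emph{Step 4: Stack boxes.}
The horizontal items have total height at most $1/\delta$, so $q\le1/(\eps\delta)\le\delta^{-2}$. Narrow every piece of group $i$ to width $u_i$.

A horizontal line inside a long gap meets at most $1/\delta$ pieces. Their group numbers form a multiset, and there are at most $(q+1)^{1/\delta}$ such multisets. Within each long gap, permute the horizontal slices so that equal multisets form one block. Then sort the pieces of each slice by group and push them to the left. Each block now consists of at most $1/\delta$ stack boxes and at most one free box.

The stack boxes made from group $i$ have width $u_i$, and their total height is that of group $i$. Hence they can hold group $i+1$. We make this assignment and leave out group $1$, which has height at most $\eps$.

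Finally, round the height of each block down to a multiple of $\eta$ and push the blocks to the bottom of their long gap. The space above them becomes a free box. Each stack box loses pieces of total height at most $\eta$.

\medskip\noindent\emph{Counting.}
We have created at most $3R+2\delta^{-3}$ single boxes, at most $3^{1/\gamma}/\gamma$ boxes per zone, and at most $(q+1)^{1/\delta}(1/\delta+1)+1$ boxes per long gap. Since $1/\gamma$ and $q$ are at most $\delta^{-2}$ and $\delta\le1/10$, the total is at most $C(R+1)-2=k-2$.

The last rounding therefore loses a height of at most $k\eta\le\eps$, which proves (d). The single and row boxes have the same area as the enlarged high items, and the stack boxes have at most the area of the horizontal items. In Step~2 these items were packed into the square together with the small items. This proves (e).
\end{proof}

\section{Algorithms}\label{sec:algorithms}

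\subsection{Scheduling Contiguous Moldable Tasks}\label{sec:mold}

We describe a procedure that receives a number $T$ and either fails or returns a schedule of makespan at most $(3/2+22\eps)T$. It does not fail if $T\ge\OPT$.

A binary search over the integers up to $np_{\max}$ finds a value $T$ for which the procedure succeeds, while $T=1$ or the procedure fails for $T-1$. Then $T\le\OPT$, and Theorem~\ref{thm:main} follows after rescaling $\eps$.

\paragraph{Step 1: Reducing the number of shapes.}
Let $U:=(1+\eps)(1+2\eps)T$. For every job $j$ and every $t\in\{\eps T/n,\,2\eps T/n,\dots,T\}$ with $\psi_j(t)<\infty$, we keep the shape of width $\psi_j(t)/m$ and height $t/U$. Each job has at most $n/\eps$ such shapes.

Suppose $T\ge\OPT$, and round the processing times of an optimal schedule up to multiples of $\eps T/n$. If we keep the order of the jobs on every machine, the makespan grows by at most $\eps T$. Replacing each machine number by the corresponding value of $\psi_j$ does not increase it. Hence one can choose a kept shape for each job so that Lemma~\ref{lem:structure} applies.

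Conversely, a packing of kept shapes with height $H$ gives a schedule of makespan at most $HU$. To obtain it, scale back and round all coordinates down. This creates no overlap, because machine numbers and true processing times are integers.

\paragraph{Step 2: Guessing the boxes.}
We enumerate all choices of the following data.
\begin{itemize}
\item The values $\delta$ and $R$, which determine $k$, $\mu$ and $\eta$.
\item A partition of the square into at most $k-2$ boxes, and the kind of each box. Vertical coordinates are multiples of $\eta$. Horizontal coordinates are given only as indices into a list of unknowns $0=\xi_0\le\xi_1\le\dots\le\xi_r=1$ with $r\le k$.
\item For each stack box $B$, a number $u_B$ that is the width of some kept shape.
\item A set of \emph{pinned} jobs, each with a shape and a place. One job is pinned to each single box, and at most $200k^5+k$ jobs are pinned to tall row boxes. Their shapes must not be higher than their boxes. At most $1/\eta$ jobs with shapes of height at most $\delta$ are pinned to the \emph{top} of the schedule.
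\item A \emph{mode}, which is $0$, $1$ or $2$.
\end{itemize}

In modes 1 and 2 we also choose a tall row box $J$ with at least $200k^4$ pinned jobs. It determines $\beta$ by~\eqref{eq:par}, and thereby the critical boxes. Let $S$ be the total width of the $k$ narrowest jobs pinned to $J$. Let $\omega$ be the smallest width of a job pinned to any tall row box, so that $S\ge k\omega$. In mode 1 we also choose a critical box $G$.

There are $n^{\Oh_\eps(1)}$ choices in total.

\paragraph{Step 3: The linear program.}
The unpinned jobs are assigned to \emph{containers}. These are the row boxes, the stack boxes, one container representing all free boxes, and the top. There are at most $k$ containers. The table shows when a shape of width $w$ and height $h$ is admissible for a container, and which load it causes there.

\begin{center}
\begin{tabular}{llll}
container & admissible if & load & capacity\\ \hline
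tall row box $B$ & $h\le h(B)$ and $w\le\omega$ & $w$ & $w(B)$\\
short row box $B$ & $h\le h(B)$ and $w\le\mu$ & $w$ & $w(B)$\\
stack box $B$ & $h\le\eta$ and $w\le u_B$ & $h$ & $h(B)$\\
free boxes & $h\le\eta$ and $w\le\eta$ & $wh$ & their total area\\
top & $h\le\delta$ and $wh\le\eta$ & $wh$ & $3\eps$
\end{tabular}
\end{center}

In mode 0, no shape is admissible for a tall row box. In mode 2, a shape must also satisfy $w\le kS$ to be admissible for a critical box.

Besides the $\xi_i$, the program has a variable $x_{j,s,c}\ge0$ for each unpinned job $j$, each of its shapes $s$, and each container $c$ for which $s$ is admissible. The constraints are as follows.
\begin{itemize}
\item The $\xi_i$ are ordered as above, and $\sum_{s,c}x_{j,s,c}=1$ for each unpinned job $j$.
\item The load of each container, including its pinned jobs, is at most its capacity.
\item Each single box is at least as wide as its job, and $w(B)\ge u_B$ for each stack box $B$.
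\item In mode 1, $w(G)\ge S$.
\end{itemize}
All box heights are fixed, and each box width is a difference of two $\xi_i$. Hence the constraints are linear. The procedure fails if no choice in Step~2 gives a feasible program.

\begin{lemma}\label{lem:feasible}
If $T\ge\OPT$, some choice in Step~2 gives a feasible program.
\end{lemma}

\begin{proof}
Take the shapes from Step~1 and the boxes from Lemma~\ref{lem:structure}, with $u_B=w(B)$ for the stack boxes. Pin the marked items to their boxes. Pin the medium items of area greater than $\eta$ to the top; there are at most $1/\eta$ of them.

Assign the unmarked high items and the horizontal items in proportion to their pieces in (c) and (d). Assign the small items to the free boxes. The unpinned medium items and the omitted horizontal pieces go to the top, whose load is then at most $\eps+2\eps$. All capacities are respected, and it remains to choose the mode.

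If every tall item is marked, we use mode 0. Otherwise, at least $200k^5$ marked items lie in tall row boxes, because there are fewer than $k$ single boxes. One of these row boxes contains at least $200k^4$ of them, and we take it as $J$. Every unmarked tall item has width at most $\omega$, so it is admissible for its boxes.

If some critical box has width at least $S$, we take it as $G$ and use mode 1. If not, consider an item with a piece in a critical box. By (c), all its pieces lie in short row boxes of the same height, and these are all critical. Its width is therefore less than $kS$, and we can use mode 2.
\end{proof}

\paragraph{Step 4: Rounding.}
Take any feasible program. Fix the values $\xi_i$ of a solution and discard the boxes of width zero. Then compute a vertex of the remaining polytope in the variables $x$.

This polytope has one equation per unpinned job and at most $k$ capacity constraints. So the number of positive variables exceeds the number of unpinned jobs by at most $k$. In particular, at most $k$ jobs have more than one positive variable. We call them \emph{split}.

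\begin{lemma}\label{lem:round}
A feasible solution with at most $k$ split jobs can be turned into a packing of one shape per job with height at most $3/2+13\eps$.
\end{lemma}

\begin{proof}
Every job that is not split has one shape and one place. Those in single, row and stack boxes fit there by the constraints. We pack the jobs assigned to the free boxes with NFDH, one box after the other. By Lemma~\ref{lem:nfdh}(b), items of total area at most $2k\eta\le2\eps$ remain, and we move them to the top. This gives a partial packing with property (P1).

Each split job is treated by the first of the following rules that applies.
\begin{enumerate}
\item If it has a positive variable for a container other than a row box, it takes the shape of that variable and goes to the top. This shape has height at most $\delta$ and area at most $\eta$.
\item If it has a positive variable for a short row box, it takes the shape of that variable and joins $L$, with that box as its home.
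\item Otherwise, all its positive variables belong to tall row boxes. It takes the narrowest of their shapes and joins $F$.
\end{enumerate}

In mode 0 the set $F$ is empty. The items of $L$ have height at most $1/2$ and total width at most $k\mu<1$. We place them side by side on the square.

In modes 1 and 2 we check the assumptions of Lemma~\ref{lem:repack}. Let $f_B$ be the load that the split jobs cause in the tall row box $B$. At least this much of the width of $B$ is unused. Each job of $F$ is at most as wide as its total load in tall row boxes, and that load is at most $\omega$ for every split job. Thus
\[
w(F)\le\sum_Bf_B\le k\omega\le S,
\]
which is (P2).

Sort the jobs pinned to $J$ by non-decreasing width. Let $Z_1,\dots,Z_k$ be the first $k$ batches of $k$ jobs each, and let $Z_0$ consist of the next $k^3$ jobs. Then $w(Z_1)=S$, and every later job has width at least $S/k$. This gives $w(Z_i)\ge S$ for $2\le i\le k$ and $w(Z_0)\ge k^2S$. The set $Z$ consists of the $k^2+k^3$ narrowest among at least $200k^4$ jobs of total width at most $1$. Hence
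\[
w(Z)\le\frac{k^2+k^3}{200k^4}\le\mu,
\]
which completes (P3).

Property (P4) follows from admissibility. Property (P5) is enforced by the constraint on $G$ in mode 1, and by admissibility in mode 2. So Lemma~\ref{lem:repack} applies.

In every mode, all jobs outside the top are now packed within height $3/2$. The jobs of the top have height at most $\delta\le\eps$ and total area at most $3\eps+2\eps+k\eta\le6\eps$. By Lemma~\ref{lem:nfdh}(a), they need an additional height of at most $13\eps$.
\end{proof}

Since $\eps\le1/10$, the resulting schedule has makespan at most
\[
(3/2+13\eps)(1+\eps)(1+2\eps)\,T\le(3/2+22\eps)\,T.
\]
For each $T$ we solve $n^{\Oh_\eps(1)}$ linear programs of polynomial encoding length. This completes the proof of Theorem~\ref{thm:main}. \qed

\subsection{Strip Packing}

We now prove Theorem~\ref{thm:strip} by making three changes to the algorithm.

\paragraph{The search for $T$.}
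Let $T_0$ be the larger of the maximum item height and the total area divided by $m$. By Lemma~\ref{lem:nfdh}(a), $T_0\le\OPT\le3T_0$. We try $T=(1+i\eps)T_0$ for $0\le i\le2/\eps$. One of these values lies in $[\OPT,(1+\eps)\OPT]$. In Step~1 we only scale the items, since each has a single shape.

\paragraph{The guessing.}
Given $T$, $\delta$ and $R$, we can compute the marked items, the widths $u_i$ and the medium items of area greater than $\eta$ by sorting. The proof of Lemma~\ref{lem:feasible} pins only these items and uses only these widths. It therefore suffices to try $\Oh_\eps(1)$ choices in Step~2.

\paragraph{The linear program.}
We restrict admissibility further. High items may use only row boxes of their rounded height, horizontal items only stack boxes and the top, small items only the free boxes, and medium items only the top. We also let a horizontal item cause the load $h$ on the top, which is at least its area. By Lemma~\ref{lem:structure}(d), the solution from Lemma~\ref{lem:feasible} remains feasible. Every solution of the new program is a solution of the old one.

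Each item now has one \emph{size}, which is its load in every container it may use. Say that two unpinned items have the same \emph{type} if they may use the same containers. There are at most $2^k$ types. We replace the variables $x$ by one variable per type and usable container, which gives the total size assigned there. This program has $\Oh_\eps(1)$ variables and constraints. A solution, and then a vertex for fixed $\xi_i$, can be found with $\Oh_\eps(1)$ arithmetic operations.

At this vertex, the number of positive variables exceeds the number of types by at most $k$. We line up the items of each type and divide the line into consecutive parts of the prescribed sizes. This takes at most $k$ cuts in total. It yields a feasible solution with at most $k$ split items, so Lemma~\ref{lem:round} applies.

Each choice costs $\Oh_\eps(1)\cdot n\log n$ operations, and the best packing found has height at most $(3/2+22\eps)(1+\eps)\OPT$. Theorem~\ref{thm:strip} follows after rescaling $\eps$. \qed

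\section{Conclusion}

Unless $\mathrm{P}=\mathrm{NP}$, the infimum of the ratios achievable in polynomial time for Contiguous Moldable Task Scheduling is $3/2$. Together with~\cite{HJRS,JR19}, this determines both thresholds of the problem: $3/2$ when $m$ is encoded in binary, and $5/4$ when it is encoded in unary.

Our proof does not give the ratio $3/2$ itself. The repacking uses all of the additional height $1/2$, while the rounding and the jobs on top need a little more. We also do not know whether the exponent of $n$ in Theorem~\ref{thm:main} can be made independent of $\eps$, as it is in Theorem~\ref{thm:strip}. Finally, the constants in both running times are far too large for practical use.

\end{document}
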